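\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,a4wide,enumerate}

\title[Fatou disks and laminarity]{Fatou disks and laminar Green currents for endomorphisms of $\mathbb{CP}^k$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\cc}{\mathbb{C}}
\newcommand{\pp}{\mathbb{P}}
\newcommand{\pk}{{\mathbb{P}^k}}
\newcommand{\e}{\varepsilon}
\newcommand{\G}{\mathcal{G}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\wJ}{\widehat J}
\newcommand{\norm}[1]{\left\Vert#1\right\Vert}
\newcommand{\abs}[1]{\left\vert#1\right\vert}
\newcommand{\bra}[1]{\left\langle #1\right\rangle}
\DeclareMathOperator{\supp}{Supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}

\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{question}[prop]{Question}

\begin{document}

\begin{abstract}
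Let $T$ be the Green current of a holomorphic endomorphism of $\mathbb{CP}^k$, and let $J_q=\mathrm{Supp}(T^q)$. We prove that for every $1\leq q\leq k-1$ the current $T^q$ is laminar, and made of Fatou disks of codimension $q$, outside the set of points that can be joined to $J_{q+1}$ by arbitrarily fine pseudo-orbits. In particular, in the basin of an arbitrary attracting set the last non-vanishing Green current is laminar. We assume no hyperbolicity and no condition on the shape of the trapping region.
\end{abstract}

\maketitle

\section*{Introduction}

\subsection{Background}
Let $f$ be a holomorphic endomorphism of $\pk$, $k\geq 2$, of degree $d\geq2$, and let $T$ be its Green current. The sets $J_q=\supp(T^q)$ decrease from the Julia set $J_1$ to the support $J_k$ of the measure of maximal entropy. A holomorphic disk, of any dimension, is a \emph{Fatou disk} if the restrictions of the iterates $f^n$ to it form a normal family.

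Since the work of Forn\ae ss and Sibony \cite{fs2}, the gap between $J_q$ and $J_{q+1}$ has been expected to come from such disks. Almost every point of $J_q\setminus J_{q+1}$, for the trace measure $\sigma_{T^q}$, should lie on a Fatou disk of codimension $q$, and $T^q$ should be there a laminar current built from these disks.

Dujardin \cite{fatou} obtained an infinitesimal version of this picture. Let $\F_x$ be the \emph{Fatou subspace} of $T_x\pk$, made of the vectors whose iterates grow at most subexponentially. He proved that $\F_x$ has codimension at most $q$ almost everywhere on $J_q\setminus J_{q+1}$, with equality when $q=1$. Whether these directions can be integrated to disks was left open. He later showed that this is not always possible \cite{nonlam}: there are endomorphisms of $\pp^2$ whose Green current is not laminar on $J_1\setminus J_2$.

The problem is therefore to find where the picture is correct. It has been established in the following situations.
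\begin{itemize}
\item[-] On $\pp^2$, under uniform hyperbolicity assumptions \cite{fs-hyp}, and for post-critically finite maps \cite{dt-genre}.
\item[-] For $q=k-1$, in the basin of infinity of a regular polynomial endomorphism of $\cc^k$ \cite{bj}.
\item[-] On $\pp^2$, in the basin of certain attracting sets \cite{daurat}. The trapping region must be a tubular neighborhood of a curve, and $f$ must have small topological degree or small Jacobian in it.
\end{itemize}
The last result, due to Daurat, is the closest to ours. It uses Pesin theory for the equilibrium measure of the attracting set \cite{dinh-attr}, which is hyperbolic under these hypotheses \cite{taflin-speed,dt-codim}. To our knowledge the case of a general attracting set was open, even on $\pp^2$ (see also the discussion following \cite[Question 3.8]{fatou}).

\subsection{Pseudo-orbits and the Julia filtration}
An $\e$-pseudo-orbit is a finite sequence $x_0,\ldots,x_n$, $n\geq1$, such that $\dist(f(x_i),x_{i+1})<\e$ for each $i$. We define the \emph{chain hull} $\wJ_q$ of $J_q$ as the set of points $x$ such that, for every $\e>0$, some $\e$-pseudo-orbit goes from $x$ to $J_q$. It is closed and contains $J_q$. For $q=k$ it is the chain recurrence class which contains $J_k$.

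A positive current is \emph{woven} in an open set if it can be written there as $\int[\Delta]\,dm(\Delta)$, where $m$ is a positive measure on a family of holomorphic disks. It is \emph{laminar} \cite{bls} if the family can be chosen so that the intersection of any two disks is open in both (possibly empty).

Our main result is that the expected picture holds, in every dimension and codimension, once $J_{q+1}$ is replaced by its chain hull.

\begin{thm}\label{thm:main}
Let $f$ be a holomorphic endomorphism of $\pk$ of degree $d\geq2$, and let $1\leq q\leq k-1$. Then $T^q$ is laminar in $\pk\setminus\wJ_{q+1}$. It admits there a laminar representation $T^q=\int[\Delta]\,dm(\Delta)$ with the following properties.
\begin{enumerate}[i.]
\item Each $\Delta$ is a Fatou disk of codimension $q$, and $\sum_{n\geq0}\big(\diam f^n(\Delta)\big)^2<\infty$.
\item Every Fatou disk of codimension $q$ through a point $x\in\Delta$ has the same germ as $\Delta$ at $x$.
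\item For $\sigma_{T^q}$-a.e.\ $x\notin\wJ_{q+1}$, one of the disks $\Delta$ passes through $x$, and $T_x\Delta=\F_x$.
\end{enumerate}
\end{thm}

The examples of \cite{nonlam} show that $\wJ_{q+1}$ cannot be replaced by $J_{q+1}$ in this statement. We prove nothing on $\wJ_{q+1}\setminus J_{q+1}$.

\subsection{Consequences and methods}
A \emph{trapping region} is an open set $U$ with $f(\overline U)\subset U$. The associated \emph{attracting set} is $\bigcap_n f^n(U)$, and its \emph{basin} is $\bigcup_n f^{-n}(U)$.

\begin{cor}\label{cor:attr}
Let $B$ be the basin of an attracting set different from $\pk$. Assume that $B$ meets $J_1$, and let $q$ be the largest integer such that $B$ meets $J_q$. Then $q\leq k-1$, and the conclusions of Theorem \ref{thm:main} hold in $B$.
\end{cor}

\begin{cor}\label{cor:hyp}
If $f$ is uniformly expanding on $J_k$, then $T^{k-1}$ is laminar and made of Fatou disks in $\pk\setminus J_k$. In particular, if an endomorphism of $\pp^2$ is expanding on $J_2$, its Green current is laminar on all of $J_1\setminus J_2$, whatever the dynamics outside $J_2$.
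\end{cor}

The disks are limits of pieces of $X_n=f^{-n}(H)$, where $H$ is a generic linear subspace of codimension $q$. By the ideas of De Th\'elin \cite{dt-lam,dt-crit} and Dinh \cite{dinh-lam}, such limits exist when the total curvature of $X_n$ is locally $O(d^{qn})$, that is, comparable to its volume. Up to harmless terms, this curvature is $dd^c\log j_n$, where $j_n$ is the Jacobian of $f^n$ in the directions normal to $X_n$. Since $\log j_n$ has size $n$, an integration by parts only gives $O(nd^{qn})$.

We remove the factor $n$ as follows. In a trapping region we compose $f$ with small random automorphisms, and consider a current $R$ which is stationary for this random system. Then $R-d^{-q}f_*R$ is the $dd^c$ of a positive current. So the curvature of $X_n$ is bounded by the difference between the averages of $\log j_n$ against $R$ and against $d^{-q}f_*R$. By the chain rule these differences telescope. No invariant measure and no Lyapunov exponent is involved.

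Subharmonicity along holomorphic families of currents in a trapping region was first exploited by Dinh \cite{dinh-attr}. Taflin \cite{taflin} combined it with pseudo-orbits to study general attracting sets. We borrow both ideas.

\subsection{Outline}
Section \ref{sec:prel} contains some general estimates and a uniqueness statement for Fatou disks. Stationary currents are studied in Section \ref{sec:stat}. In Section \ref{sec:geom} we bound the curvature of $f^{-n}(H)$ and obtain a woven structure. The proofs are completed in Section \ref{sec:lam}.

\section{Preliminaries on Green currents}\label{sec:prel}

\subsection{Notation and basic estimates}
We fix $1\leq q\leq k-1$ and put $p=k-q$. The Fubini--Study form $\omega$ is normalized by $\int\omega^k=1$. For forms and currents, positive means strongly positive. The letter $C$ denotes constants which do not depend on $n$.

We use the following standard facts \cite{ds-survey}. One can write
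$$T_n:=d^{-n}(f^n)^*\omega=\omega+dd^cg_n,\qquad T=\omega+dd^cg,\qquad \norm{g-g_n}_\infty\leq Cd^{-n}.$$
The sets $J_q$ are totally invariant, and $f^*T^q=d^qT^q$. The measure $\sigma=T^q\wedge\omega^p$, which is $\sigma_{T^q}$ up to a constant, gives no mass to proper analytic sets. Hence images and preimages of $\sigma$-null sets are $\sigma$-null.

Put $\Lambda=d^{-q}f_*$. This operator preserves the mass of positive closed $(p,p)$ currents $S$. The measure $T^q\wedge S$ depends continuously on $S$, and $T^q\wedge\Lambda S=f_*(T^q\wedge S)$.

If $A$ is a compact set disjoint from $J_{q+1}$, then by \cite[proof of Theorem 3.4]{fatou}
\begin{equation}\label{eq:energy}
\sup_n\int_A T^q\wedge(f^n)^*\omega\wedge\omega^{p-1}<\infty.
\end{equation}

Let $\varphi$ be a smooth function with $dd^c\varphi\geq-\Theta$, where $\Theta$ is a smooth positive closed $(1,1)$ form of mass at most $Cd^n$. Then for every $l\geq0$
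\begin{equation}\label{eq:compare}
\abs{\int\varphi\,(T^q-T_{n+l}^q)\wedge\omega^p}\leq C'd^{-l}.
\end{equation}
Indeed, $T^q-T^q_{n+l}=dd^c\big((g-g_{n+l})\sum_{i<q}T^i\wedge T_{n+l}^{q-1-i}\big)$, and $dd^c\varphi$ is the difference of two positive closed forms of mass at most $Cd^n$.

The next lemma is classical (compare \cite{dinh-attr,taflin}).

\begin{lem}\label{lem:limit}
Let $\chi\geq0$ be a smooth function, and assume that $\Lambda^{n_j}(\chi\omega^p)\to S$ with $n_j\to\infty$. Then $S$ is closed and $(f^{n_j})_*(\chi\sigma)\to T^q\wedge S$.
\end{lem}

\begin{proof}
If $\alpha$ is a test form of bidegree $(q,q-1)$, the Cauchy--Schwarz inequality gives
$$\abs{\int d\chi\wedge\omega^p\wedge(f^n)^*\alpha}^2\leq C\int\omega^{p+1}\wedge(f^n)^*\omega^{q-1}\cdot\int\omega^p\wedge(f^n)^*\omega^q=Cd^{2qn-n}.$$
So $S$ is closed. If $\varphi$ is smooth, \eqref{eq:compare} applies to $\chi\cdot(\varphi\circ f^n)$ and yields
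$$\int\chi\cdot(\varphi\circ f^n)\,d\sigma=\bra{\Lambda^n(\chi\omega^p),\varphi T_l^q}+O(d^{-l}).$$
Let first $n=n_j\to\infty$, and then $l\to\infty$.
\end{proof}

\subsection{Uniqueness of Fatou disks}\label{subs:unique}
Let $s_{1,n}\geq\cdots\geq s_{k,n}$ be the singular values of $df^n$. Let $a_n$ and $b_n$ be the squared Hilbert--Schmidt norms of $\bigwedge^qdf^n$ and $\bigwedge^{q-1}df^n$, with $b_n=1$ if $q=1$. Put
$$u_n=\log(1+b_n+a_n),\qquad v_n=\log(1+b_n),\qquad\varphi_n=e^{v_n-u_n}\in(0,1].$$
The functions $e^{u_n}$ and $e^{v_n}$ are squared norms of holomorphic sections of Hermitian bundles whose curvature is bounded by a multiple of $\omega+(f^n)^*\omega$. So there is a constant $C_*$ such that
\begin{equation}\label{eq:qpsh}
dd^cu_n\geq-\Omega_n\quad\text{and}\quad dd^cv_n\geq-\Omega_n,\qquad\text{where }\Omega_n=C_*\big(\omega+(f^n)^*\omega\big).
\end{equation}
The chain rule gives $u_{n+1}\leq u_n\circ f+C$. Finally $a_n\leq Cs_{q,n}^2b_n$, so that
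\begin{equation}\label{eq:phi}
\varphi_n\geq(1+Cs_{q,n}^2)^{-1}.
\end{equation}

\begin{lem}\label{lem:phi}
There exists $\theta<1$ such that $\int\varphi_n\,d\sigma\leq C\theta^n$.
\end{lem}

\begin{proof}
By \eqref{eq:qpsh},
$$dd^c\varphi_n\geq\varphi_n\,dd^c(v_n-u_n)\geq-(\Omega_n+dd^cu_n),$$
so \eqref{eq:compare} applies to $\varphi_n$. Up to constant factors,
$$a_n\omega^k=(f^n)^*\omega^q\wedge\omega^p\quad\text{and}\quad b_n\omega^k=(f^n)^*\omega^{q-1}\wedge\omega^{p+1}.$$
Since $\varphi_na_n\leq1+b_n$, we get $\int\varphi_nT_n^q\wedge\omega^p\leq Cd^{-n}$. Moreover $T^q_{n+l}\leq C_1^lT_n^q$ for some constant $C_1$. Therefore
$$\int\varphi_n\,d\sigma\leq C(C_1^ld^{-n}+d^{-l}),$$
and it suffices to take $l=\lfloor\delta n\rfloor$ with $\delta$ small.
\end{proof}

By \eqref{eq:phi} and the Borel--Cantelli lemma, $s_{q,n}(x)$ grows exponentially for $\sigma$-a.e.\ $x$. The min-max principle then gives $\dim\F_x\leq p$ almost everywhere. Also, the $F_\sigma$ set
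$$N=\big\{x,\ \sup\nolimits_ns_{q,n}(x)<\infty\big\}$$
is $\sigma$-null.

\begin{lem}\label{lem:unique}
If $x\notin N$, any two Fatou disks of dimension $p$ through $x$ have the same germ at $x$.
\end{lem}

\begin{proof}
Let $F\subset T_x\pk$ be the space of vectors $v$ for which $\norm{df^n_x(v)}$ is bounded. Since $x\notin N$ we have $\dim F\leq p$. So both disks have tangent space $F$. In a chart centered at $x$, write them as the graphs of $h_1,h_2:(F,0)\to(F^\perp,0)$.

Assume that $h_1\neq h_2$, and let $P$ be the homogeneous term of lowest degree of $h_1-h_2$. In a chart around $f^n(x)$, the term of the same degree of
$$f^n\circ(\mathrm{id}+h_1)-f^n\circ(\mathrm{id}+h_2)$$
is $df^n_x\circ P$. It is bounded in $n$, by normality and the Cauchy estimates. Hence $P$ takes its values in $F\cap F^\perp=\{0\}$, a contradiction.
\end{proof}

\section{Stationary currents in a trapping region}\label{sec:stat}

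In this section $U$ is a trapping region such that $\overline U\cap J_{q+1}=\emptyset$, and $B$ is its basin. By total invariance, $B\cap J_{q+1}=\emptyset$.

\subsection{Random perturbations}
For a small $(k+1)\times(k+1)$ matrix $M$, let $\gamma_M$ be the automorphism of $\pk$ induced by $I+M$. Fix a smooth radial probability measure $\rho$ on the space of matrices, with positive density near $0$. We take it supported in a ball so small that the sets $\gamma_M\gamma_{M'}f(\overline U)$, for $M$ and $M'$ in this ball, lie in a fixed compact subset of $U$. Put
$$KS=\int(\gamma_M)_*S\,d\rho(M),\qquad K_\e S=\int(\gamma_{\e M})_*S\,d\rho(M)\quad(0<\e\leq1).$$

These are the usual regularizations on $\pk$ \cite{ds-super}. The operator $K$ maps currents of bounded mass to a bounded family of smooth forms. If $S$ is a positive $(p,p)$ current, then $KS$ is \emph{strictly} positive at every point $y\in\supp(S)$, that is, $KS\geq c\,\omega^p$ near $y$ for some $c>0$. Indeed, automorphisms act transitively on the bundle of tangent $q$-planes. So $KS(y)$ is an average of decomposable positive forms, with a density which is positive on an open set of planes.

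Let $L=K^2\Lambda$. A \emph{stationary current} is a non-zero positive closed $(p,p)$ current $R$, with support in $U$, such that $LR=R$. It is a smooth form. We let $V_R$ be the open set where $K\Lambda R$ is strictly positive. Then
$$f(\supp R)=\supp(\Lambda R)\subset V_R\subset\supp(R).$$
Hence $V_R$ is a trapping region, and its basin contains $\supp(R)$.

\subsection{The telescoping inequality}
Call a real $(q,q)$ current $\Phi$ on $U$ \emph{admissible} if $dd^c\Phi\geq0$ and $\Phi$ is either a continuous form or of the form $uT^q$ with $u$ continuous. In the second case $\bra{S,\Phi}$ means $\int u\,T^q\wedge S$.

\begin{prop}\label{prop:jensen}
Let $R$ be a stationary current and $A$ a compact subset of $V_R$. There exists $c>0$ such that for every admissible $\Phi$,
$$c\int_Add^c\Phi\wedge\omega^{p-1}\leq\bra{R,\Phi}-\bra{\Lambda R,\Phi}.$$
\end{prop}

\begin{proof}
Assume first that $\Phi$ is smooth. Let $S$ be either $\Lambda R$ or $K\Lambda R$, and put
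$$h_M(t)=\bra{(\gamma_{tM})_*S,\Phi},\qquad\abs t\leq1.$$
Let $\xi=\xi_{t,M}$ be the holomorphic vector field which generates the family $t\mapsto\gamma_{tM}$. Since $S$ is closed, the Laplacian of $h_M$ is, up to a positive constant, the pairing of $(\gamma_{tM})_*S$ with the contraction of $dd^c\Phi$ by $i\xi\wedge\overline\xi$. In particular $h_M$ is subharmonic. Since $\rho$ is invariant under $M\mapsto e^{i\vartheta}M$, Jensen's formula gives
\begin{equation}\label{eq:jensen}
\bra{KS-S,\Phi}=\int d\rho(M)\int_{\abs t<1}\log\frac1{\abs t}\,dd^ch_M\geq0.
\end{equation}

Now let $S=K\Lambda R$. For small $\abs t$ we have $(\gamma_{tM})_*S\geq c\,\omega^p$ on $A$. Moreover the vectors $\xi_{0,M}(y)$ fill a neighborhood of $0$ in $T_y\pk$. So for small $\abs t$ the $\rho$-average of $i\xi\wedge\overline\xi$ is uniformly positive definite. The right hand side of \eqref{eq:jensen} is thus at least $c'\int_Add^c\Phi\wedge\omega^{p-1}$. Adding the two instances of \eqref{eq:jensen}, and using $K^2\Lambda R=R$, we get the result.

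In general, apply this to the smooth forms $K_\e^*\Phi$ and to a compact neighborhood of $A$ in $V_R$, and let $\e\to0$. The right hand side converges in both admissible cases. In the second one this follows from the continuity of $S\mapsto T^q\wedge S$.
\end{proof}

Summing over $n$ gives the following.

\begin{cor}\label{cor:telescope}
Let $(\Phi_n)$ be admissible currents such that $\bra{R,\Phi_n}$ is bounded from below and
$$\bra{R,\Phi_{n+1}}\leq\bra{\Lambda R,\Phi_n}+C_0$$
for some $C_0\geq0$. Then for every compact set $A\subset V_R$ and every $l\geq1$,
$$\sum_{n<l}\int_Add^c\Phi_n\wedge\omega^{p-1}\leq C(1+C_0l).$$
\end{cor}

Here are two applications. On $U$ we have $T\wedge T^q=0$, hence
$$dd^c(-g\circ f^n)\wedge T^q=(f^n)^*\omega\wedge T^q.$$
So $\Phi_n=-(g\circ f^n)T^q$ satisfies the assumptions with $C_0=0$, and
\begin{equation}\label{eq:summable}
\sum_{n\geq0}\int_AT^q\wedge(f^n)^*\omega\wedge\omega^{p-1}<\infty.
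\end{equation}
Next take $\Phi_n=\big(u_n-C_*g-C_*\,g\circ f^n\big)T^q$. It is admissible by \eqref{eq:qpsh}. Since $u_n\geq0$ and $u_{n+1}\leq u_n\circ f+C$, the corollary applies and gives
\begin{equation}\label{eq:un}
\liminf_{n\to\infty}\int_AT^q\wedge(dd^cu_n+\Omega_n)\wedge\omega^{p-1}<\infty.
\end{equation}

\subsection{Typical orbits enter a stationary region}
The sets $V_R$ can be much smaller than $U$. They nevertheless capture almost every orbit.

\begin{thm}\label{thm:capture}
For $\sigma$-a.e.\ $x\in B$ there are a stationary current $R$ and an integer $n$ such that $f^n(x)\in V_R$.
\end{thm}

\begin{proof}
Let $E$ be the set of points of $B$ which lie in the basin of no $V_R$. It is totally invariant. We must show that $T_E=\mathbf 1_ET^q$ vanishes.

\medskip\noindent{\bf Step 1.} $T_E$ is closed in $B$.

Let $V\subset U$ be a trapping region with basin $B'$. Let $\chi$ be a cut-off function with support in $V$, equal to $1$ near $f(\overline V)$. Then $\chi\circ f^n\to\mathbf 1_{B'}$ pointwise. The form $d(\chi\circ f^n)$ vanishes outside
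$$D_n=f^{-n}(V)\setminus f^{-(n-1)}(V).$$
The $D_n$ are disjoint, so $\sigma(D_n)\to0$. By Cauchy--Schwarz and \eqref{eq:energy}, the mass of $d(\chi\circ f^n)\wedge T^q$ on a compact subset of $B$ is $O(\sigma(D_n)^{1/2})$. Hence $\mathbf 1_{B'}T^q$ is closed in $B$.

A finite union of trapping regions is a trapping region, and $B\setminus E$ is a countable union of basins. The claim follows by monotone convergence.

\medskip\noindent{\bf Step 2.} If $R$ is a smooth closed $(p,p)$ form with compact support in $U$, then $\bra{T_E,LR}=\bra{T_E,R}$.

The smooth forms $LR$ and $K_\e\Lambda R$ are both cohomologous to $\Lambda R$ with compact support in $U$. By Step 1,
$$\bra{T_E,LR}=\bra{T_E,K_\e\Lambda R}=d^{-q}\bra{f^*K_\e^*T_E,R}.$$
As $\e\to0$, $f^*K_\e^*T_E$ converges to $d^qT_E$ outside the critical set. It is dominated by $f^*K_\e^*T^q$, which converges to $d^qT^q$ because the potentials of $T$ are continuous. So its cluster values give no mass to the critical set, and $f^*K^*_\e T_E\to d^qT_E$.

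\medskip\noindent{\bf Step 3.} Conclusion.

Assume that $T_E\neq0$. Choose a smooth $\chi\geq0$ with compact support in $B$ and $\int_E\chi\,d\sigma>0$. Let $S=\lim\Lambda^{n_j}(\chi\omega^p)$ be a cluster value. It is supported in $f(\overline U)$, and it is closed by Lemma \ref{lem:limit}.

The measures $(f^{n_j})_*(\chi\mathbf 1_E\sigma)$ have constant positive mass. For large $j$ they are carried by the compact set $\supp(T_E)\cap\overline U$. By Lemma \ref{lem:limit} their cluster values are dominated by $T^q\wedge S$. Hence $\supp(S)$ meets $\supp(T_E)$. Since $R_0=KS$ is strictly positive on $\supp(S)$, we get $\bra{T_E,R_0}>0$.

The averages $\frac1l\sum_{n<l}L^nR_0$ have constant mass and are supported in a fixed compact subset of $U$. They form a bounded family of smooth forms. Any cluster value $R$ is a stationary current, and $\bra{T_E,R}=\bra{T_E,R_0}>0$ by Step 2. This is absurd, since $\supp(R)$ lies in the basin of $V_R$ and is therefore disjoint from $E$.
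\end{proof}

\section{Geometry of iterated preimages}\label{sec:geom}

\subsection{The curvature estimate}
Let $X$ be a complex submanifold of codimension $q$ of $\pk$. Its Gauss map sends a point to the projective subspace tangent to $X$ there. We denote by $\G$ the pull-back to $X$ of the Fubini--Study form of the Pl\"ucker space.

Let $dH$ be the invariant probability measure on the Grassmannian of linear subspaces of codimension $q$, so that $\int[H]\,dH=\omega^q$. For almost every $H$, all the maps $f^n$ are transverse to $H$, so that $X_{n,H}=f^{-n}(H)$ is smooth. For almost every $H$ we also have $d^{-qn}[X_{n,H}]\to T^q$ \cite{rs}.

\begin{thm}\label{thm:curv}
Let $U$ be as in Section \ref{sec:stat}, let $R$ be a stationary current, and let $A\subset V_R$ be compact. Then for almost every $H$,
$$\liminf_{n\to\infty}\frac1{d^{qn}}\int_{X_{n,H}\cap A}\G\wedge\omega^{p-1}<\infty.$$
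\end{thm}

\begin{proof}
For $y\in H$, let $\eta_H(y)$ be a unit $(q,0)$ covector conormal to $H$, and put $\theta_H=i^{q^2}\eta_H\wedge\overline\eta_H$. For $x\in X_{n,H}$ define
$$j_{n,H}(x)=\norm{(df^n_x)^*\eta_H}.$$
By the chain rule,
\begin{equation}\label{eq:chain}
\log j_{n+1,H}\leq\log j_{n,H}\circ f+C\quad\text{on }X_{n+1,H}.
\end{equation}

Let $F$ be a homogeneous lift of $f$ to $\cc^{k+1}$, and write $H=\{\ell_1=\cdots=\ell_q=0\}$ with orthonormal linear forms $\ell_i$. On the cone over $X_{n,H}$,
$$j_{n,H}=\norm{d(\ell_1\circ F^n)\wedge\cdots\wedge d(\ell_q\circ F^n)}\,\frac{\norm z^q}{\norm{F^n(z)}^q}.$$
The exterior product gives the Pl\"ucker coordinates of the tangent space. Hence
\begin{equation}\label{eq:ddcj}
dd^c\log j_{n,H}=\G-q(f^n)^*\omega+q\,\omega\quad\text{on }X_{n,H}.
\end{equation}

Now average over $H$, by setting
$$\Psi_n=d^{-qn}\int\log j_{n,H}\,[X_{n,H}]\,dH,\qquad\G_n=d^{-qn}\int\G\wedge[X_{n,H}]\,dH.$$
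By unitary invariance, $\Psi_n$ is the form whose value at $x$ is
$$c\,d^{-qn}\int_{H\ni f^n(x)}\log j_{n,H}(x)\ (df^n_x)^*\theta_H.$$
Here $c>0$ is a constant, and the integral is taken with respect to the invariant probability measure on the subspaces through $f^n(x)$. The norm of $(df^n_x)^*\theta_H$ is proportional to $j_{n,H}^2$, and the function $j^2\log j$ is continuous and bounded from below on $[0,\infty)$. So $\Psi_n$ is a continuous form, and $\bra{R,\Psi_n}\geq-C$. From \eqref{eq:chain} we get
$$\bra{R,\Psi_{n+1}}\leq\bra{R,d^{-q}f^*\Psi_n}+C\bra{R,T^q_{n+1}}=\bra{\Lambda R,\Psi_n}+C',$$
and from \eqref{eq:ddcj},
$$dd^c\Psi_n\geq\G_n-q\,d^{-qn}(f^n)^*\omega^{q+1}.$$

It remains to absorb the last term. For small $\e$, the smooth form $K_\e T^{q+1}$ vanishes on $U$ and is cohomologous to $\omega^{q+1}$. So there is a smooth real $(q,q)$ form $\psi$ on $\pk$ with $dd^c\psi=\omega^{q+1}$ on $U$. Put
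$$\Phi_n=\Psi_n+q\,d^{-qn}(f^n)^*\psi.$$
Since $f^n(U)\subset U$, we have $dd^c\Phi_n\geq\G_n\geq0$ on $U$. The pairing of $R$ with $d^{-qn}(f^n)^*\psi$ equals $\bra{\Lambda^nR,\psi}$, which is bounded. Thus Corollary \ref{cor:telescope} applies, and
$$\liminf_{n\to\infty}\int_A\G_n\wedge\omega^{p-1}<\infty.$$
Fatou's lemma in the variable $H$ concludes the proof.
\end{proof}

\subsection{From curvature to disks}
We now work in a ball $O\subset\cc^k$, with Euclidean K\"ahler form $\beta$. For a submanifold $X\subset O$ we use the affine Gauss map $x\mapsto T_xX$, and we denote the corresponding form by $\G'$. On bounded sets the affine tangent plane is a smooth function of the projective one, so $\G'\leq C\G$.

The following criterion is of the type proved in \cite{dinh-lam,dt-crit}. We give a proof of the exact form that we need.

\begin{prop}\label{prop:woven}
Let $(X_n)$ be closed $p$-dimensional complex submanifolds of $O$, and let $w_n>0$. Assume that
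$$w_n^{-1}[X_n]\to S\qquad\text{and}\qquad\int_{X_n}\G'\wedge\beta^{p-1}\leq Cw_n.$$
Then on every ball $O'\Subset O$ we can write $S=\int[\Delta]\,dm(\Delta)$, where the $\Delta\subset O$ are graphs over cubes of $\cc^p$.
\end{prop}

Fix unitary coordinates $(z,w)\in\cc^p\times\cc^q$, and let $\pi(z,w)=z$. The \emph{slope} of a $p$-plane is the norm of the linear map $\cc^p\to\cc^q$ of which it is the graph. It is $+\infty$ if the plane is not a graph.

\begin{lem}\label{lem:graph}
Let $A\subset O$ be compact and $\lambda\geq1$. There are constants $C_\lambda$ and $r_\lambda>0$ with the following property. Let $X$ be a closed $p$-dimensional submanifold of $O$, and let $r<r_\lambda$. Outside a subset of $X$ of volume at most
$$C_\lambda r^2\int_X\G'\wedge\beta^{p-1},$$
every $x\in X\cap A$ at which $X$ has slope at most $\lambda$ lies on a graph over $B(\pi(x),r)$ which is contained in $X$ and has slope at most $C_\lambda$.
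\end{lem}

Let us admit this for the moment.

\begin{proof}[Proof of Proposition \ref{prop:woven}]
Put $A=\overline{O'}$. Lift the measure $w_n^{-1}\beta^p|_{X_n\cap A}$ to the bundle of $p$-planes by the Gauss map, and extract a convergent subsequence. For generic unitary coordinates, the limit gives no mass to the planes of infinite slope. In such coordinates, the part of $X_n\cap A$ where the slope is at least $\lambda$ has volume at most $\e(\lambda)w_n$ for large $n$, where $\e(\lambda)\to0$ as $\lambda\to\infty$.

Subdivide $\cc^p$ into dyadic cubes $Q$ of size $2^{-j}$, with $j\geq j_0$ large. A graph over $Q$ is \emph{good} if it meets $A$ and extends to a graph over $2Q$, of slope at most $2^{j/2}$, contained in $X_n$. By Lemma \ref{lem:graph}, the part of $X_n\cap A$ which is not covered by good graphs of generation $j$ has volume at most $\e_jw_n$ for large $n$, where $\e_j\to0$.

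Let $m_{n,j}$ be $w_n^{-1}$ times the counting measure on the good graphs of generation $j$ which are not contained in a good graph of an earlier generation. For fixed $n$ all these graphs are disjoint. For fixed $j$, the $m_{n,j}$ have bounded mass and live on a compact space of graphs, on which $\Delta\mapsto[\Delta]$ is continuous. After a diagonal extraction, $m_{n,j}\to m_j$ for all $j$. Then
$$S-\sum_{i\leq j}\int[\Delta]\,dm_i(\Delta)$$
is positive, and its mass on $O'$ is $O(\e_j)$. So $m=\sum_jm_j$ is suitable.
\end{proof}

Lemma \ref{lem:graph} will be reduced by slicing to a statement about curves. Let $Y$ be a Riemann surface with holomorphic $1$-forms $\alpha_1,\ldots,\alpha_s$ without common zero. Endow it with the metric $\sum\abs{\alpha_i}^2$, and let
$$G=[\alpha_1:\cdots:\alpha_s]:Y\to\pp^{s-1}.$$
Locally $Y$ is isometric to the holomorphic curve $(\int\alpha_i)_i$ in $\cc^s$, whose Gauss map is $G$. Its curvature is therefore $-\kappa$, where $\kappa$ is a constant multiple of $\norm{dG}^2$.

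Given a small $\delta>0$, call $y$ \emph{$r$-regular} if the oscillation of $G$ on the intrinsic ball $B(y,r/2)$ is at most $\delta$.

\begin{lem}\label{lem:curve}
The set of points $y$ which are not $r$-regular, and for which $B(y,3r)\Subset Y$, has area at most $C_\delta\,r^2\int_Y\kappa$.
\end{lem}

\begin{proof}
The proof combines two classical arguments \cite{choi-schoen,fiala}. We claim first that such a point satisfies
$$\int_{B(y,r)}\kappa\geq c\,\delta^2.$$
Indeed, the function $(r-\dist(y,\cdot))\norm{dG}$ has a maximum at least $\delta/2$ on $B(y,r)$. Let $y'$ be a point where it is attained, and let $a=\norm{dG(y')}$. The ball $B(y',\delta/4a)$ lies in $B(y,r)$, and $\norm{dG}\leq2a$ on it. So near $y'$ the curve contains a graph of slope at most $1$ over a disk of radius comparable to $\delta/a$. The second derivative of the graphing function is holomorphic, and its norm is comparable to $\norm{dG}$. The claim follows from the submean inequality.

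Choose a maximal set $Z$ of such points for which the balls $B(y,r)$ are disjoint. Then $\#Z\leq C_\delta\int\kappa$, and the set to be estimated lies in the $2r$-neighborhood of $Z$.

Use polar coordinates around each point of $Z$. Follow each geodesic as long as it minimizes the distance to $Z$, and at most up to length $2r$. Let $t_*$ be the resulting length. The area density $J$ satisfies $J''=\kappa J$, $J(0)=0$ and $J'(0)=1$. Hence
$$J(t)\leq t\Big(1+\int_0^{t_*}\kappa J\Big)\quad\text{for }t\leq t_*.$$
Integrating, we see that the $2r$-neighborhood of $Z$ has area at most $4\pi r^2\,\#Z+2r^2\int\kappa$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:graph}]
Let $\ell$ be an affine line in $\cc^p$. After a unitary change of the coordinates $z$, it is defined by fixing $z_2,\ldots,z_p$. For almost every $\ell$, the subspace $\pi^{-1}(\ell)$ is transverse to $X$, and $Y=X\cap\pi^{-1}(\ell)$ is a smooth curve. If $p=1$ we simply take $Y=X$.

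For each set $I$ of $p$ coordinates of $\cc^k$, let $dx_I$ be the product of their differentials. Define a holomorphic $1$-form $\alpha_I$ on $Y$ by
$$dx_I|_X=\alpha_I\wedge dz_2\wedge\cdots\wedge dz_p\quad\text{along }Y.$$
The map $G=[\alpha_I]$ is the Gauss map of $X$ restricted to $Y$. So $\int_Y\kappa$ is a constant multiple of $\int_Y\G'$. The $\alpha_I$ include $\pm dz_1$ and the $\pm dw_i$, so the metric $\sum\abs{\alpha_I}^2$ dominates the Euclidean one. In particular $B(y,3r)\Subset Y$ for $y\in Y\cap A$ and small $r$. Where $X$ has slope at most $2\lambda$, this metric is bounded by $C_\lambda\abs{dz_1}^2$.

Choose $\delta$ so that a plane which is $\delta$-close to a plane of slope at most $\lambda$ has slope at most $2\lambda$. Suppose that $X$ has slope at most $\lambda$ at $x\in A$, and that $x$ is $r$-regular in $Y$. Then the local inverse of $\pi|_X$ at $x$ extends along $\ell$ to the disk of radius $c_\lambda r$, with values in the Euclidean ball $B(x,r/2)$.

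Now integrate Lemma \ref{lem:curve} over $\ell$. By Crofton's formula, the pairs formed by a point $x\in X\cap A$ and a direction at $\pi(x)$ for which $x$ is not $r$-regular have measure at most
$$C_\lambda r^2\int_X\G'\wedge\beta^{p-1}.$$
Here points are measured by $\pi^*\beta^p$, which is comparable to the volume of $X$ where the slope is at most $\lambda$. So outside a set of the required volume, $x$ is $r$-regular for at least half of the directions.

We finally use the theorem of Sibony and Wong \cite{sw}. It says that if a germ of holomorphic function at $0\in\cc^p$ extends along half of the lines through $0$ to the disk of radius $t$, with modulus at most $b$, then it extends to $B(0,ct)$ with modulus at most $b$, where $c$ depends only on $p$. Thus the inverse of $\pi|_X$ extends to a ball of radius $c'_\lambda r$, with values at distance $O(r)$ from $x$. Its graph lies in $X$ by analytic continuation. The Cauchy estimates bound its slope on the ball of half the radius. Rescaling $r$ gives the statement.
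\end{proof}

\section{Laminarity}\label{sec:lam}

\subsection{Proof of Theorem \ref{thm:main}}
Call a disk $\Delta$ of dimension $p$ \emph{stable} if
$$\Delta\cap N=\emptyset\qquad\text{and}\qquad\sum_n\big(\diam f^n(\Delta)\big)^2<\infty.$$
A stable disk is a Fatou disk. By Lemma \ref{lem:unique} it satisfies {\em ii}. In particular the intersection of two stable disks is open in both. So any representation of $T^q$ as an integral of stable disks is laminar and satisfies {\em i} and {\em ii}. It also satisfies {\em iii}, because $T_x\Delta\subset\F_x$ and $\dim\F_x\leq p$ almost everywhere. It remains to construct such a representation.

We will use the following operation. Suppose that an open subset is prescribed in each disk of a representation. The restriction of the current to these subsets is again an integral of disks: in the parametrization of each disk, keep the maximal dyadic cubes whose closure lies in the prescribed subset.

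\medskip\noindent{\bf Step 1.} Reduction to a trapping region.

The complement of $\wJ_{q+1}$ is the union of the basins of the trapping regions $U$ with $\overline U\cap J_{q+1}=\emptyset$. This is a standard argument of Conley \cite{conley}. If $x$ lies in such a basin, every sufficiently fine pseudo-orbit from $x$ stays in the basin, and so it avoids $J_{q+1}$. Conversely, assume that no $\e$-pseudo-orbit goes from $x$ to $J_{q+1}$. The set $U$ of endpoints of the $\e$-pseudo-orbits issued from $x$ is open, contains $f(x)$, and satisfies $f(\overline U)\subset U$. It is disjoint from $J_{q+1}$, hence so is $\overline U$.

Countably many of these basins cover $\pk\setminus\wJ_{q+1}$. We fix one of them, together with a stationary current $R$, and work in a coordinate ball $O\Subset V_R$.

\medskip\noindent{\bf Step 2.} $T^q$ is locally an integral of contracted disks in $V_R$.

Apply Theorem \ref{thm:curv} with $A=\overline O$. For a generic $H$, a subsequence of $(X_{n,H}\cap O)$ satisfies the assumptions of Proposition \ref{prop:woven}, with $w_n=d^{qn}$ and $S=T^q$. So on any ball $O'\Subset O$ we have $T^q=\int[\Delta]\,dm(\Delta)$.

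By \eqref{eq:summable}, for $m$-a.e.\ $\Delta$,
$$\sum_n\int_\Delta(f^n)^*\omega\wedge\omega^{p-1}<\infty.$$
Recall the area-diameter inequality \cite[\S5]{fatou}. If $D\subset\cc^p$ is a bounded convex domain and $D'\Subset D$, then for every holomorphic map $h:D\to\pk$,
$$\big(\diam h(D')\big)^2\leq C(D,D')\int_Dh^*\omega\wedge\beta^{p-1}.$$
It follows that $\sum_n(\diam f^n(\Delta'))^2<\infty$ for every $\Delta'\Subset\Delta$.

\medskip\noindent{\bf Step 3.} For $m$-a.e.\ $\Delta$, the set $N\cap\Delta$ is locally contained in a proper analytic subset of $\Delta$.

By Lemma \ref{lem:phi}, for $m$-a.e.\ $\Delta$ we have $\varphi_n\to0$ almost everywhere on $\Delta$. By \eqref{eq:un} and Fatou's lemma, for $m$-a.e.\ $\Delta$ there is a subsequence along which
$$\int_\Delta(dd^cu_n+\Omega_n)\wedge\omega^{p-1}$$
is bounded. Fix such a disk and such a subsequence, and a small ball $D\Subset\Delta$.

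By Step 2, for large $n$ the set $f^n(D)$ lies well inside a chart of a fixed finite atlas. Let $P_n$ and $Q_n$ be the matrices of $\bigwedge^{q-1}df^n$ and $\bigwedge^qdf^n$ in these charts. Then $F_n=(1,P_n,Q_n)$ is a holomorphic map from $D$ to a fixed vector space, and $u_n-\log\norm{F_n}^2$ is uniformly bounded. By Stokes' formula, $dd^c\log\norm{F_n}$ has locally bounded mass on $D$.

After shrinking $D$, these currents therefore have plurisubharmonic potentials which are bounded in $L^1$ and bounded from above. In other words, there are holomorphic functions $h_n$ such that $e^{h_n}F_n$ is bounded and $\log\norm{e^{h_n}F_n}$ is bounded in $L^1$. By Montel's theorem, a subsequence of $(e^{h_n}F_n)$ converges locally uniformly to a map $(\alpha,P,Q)$ which is not identically zero.

Up to bounded factors,
$$\varphi_n=\frac{1+\norm{P_n}^2}{\norm{F_n}^2}.$$
Since $\varphi_n\to0$ almost everywhere, we get $\alpha\equiv0$ and $P\equiv0$. Hence $Q\not\equiv0$, and along the subsequence $\varphi_n(y)\to0$ at \emph{every} point $y$ where $Q(y)\neq0$. By \eqref{eq:phi}, such a point is not in $N$.

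\medskip\noindent{\bf Step 4.} Conclusion.

By Step 3, the closure of $N\cap\Delta$ has zero volume in $\Delta$. Remove it and subdivide as explained above. This is a measurable operation, because $N$ is an $F_\sigma$ set. We find that $T^q$ is an integral of stable disks near every point of $V_R$.

By Theorem \ref{thm:capture}, for $\sigma$-a.e.\ $x\notin\wJ_{q+1}$ some iterate $f^n$ maps $x$ into one of the sets $V_R$. We may also assume that $f^n$ is a local biholomorphism at $x$. Its local inverse maps stable disks to stable disks, and $T^q=d^{-qn}(f^n)^*T^q$. So $T^q$ is an integral of stable disks near $x$.

By the Besicovitch--Vitali covering theorem, $\sigma$-almost all of $\pk\setminus\wJ_{q+1}$ is covered by countably many disjoint balls in which this holds. Restricting the disks to these balls and adding the representations, we obtain the theorem.\qed

\subsection{Proof of the corollaries}
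Let $U$ be a trapping region which meets $J_k$. The preimages of a generic point of $\pk$ accumulate on all of $J_k$ \cite{ds-survey}, so a generic point lies in some $f^n(U)\subset U$. Thus $\overline U=\pk$, and $U\supset f(\overline U)=\pk$. This shows that $q\leq k-1$ in Corollary \ref{cor:attr}. By the choice of $q$, the basin $B$ is disjoint from $J_{q+1}$. By Step 1 it is disjoint from $\wJ_{q+1}$, and Corollary \ref{cor:attr} follows.

Assume now that $f$ is expanding on $J_k$, and choose an adapted metric. Since $J_k$ is totally invariant, near $J_k$ all the inverse branches of $f$ contract the distance to $J_k$. So the complement of a small closed neighborhood of $J_k$ is a trapping region with basin $\pk\setminus J_k$. Hence $\wJ_k=J_k$, which proves Corollary \ref{cor:hyp}.\qed

\subsection{Examples and comments}
The theorem has content in every codimension. The map $[z_0^d:\cdots:z_k^d]$ has attracting linear subspaces of every dimension $q<k$. Their trapping regions persist under perturbation, and the corresponding attracting sets are in general no longer algebraic. For a regular polynomial endomorphism of $\cc^k$ and $q=k-1$, Corollary \ref{cor:attr} gives back the laminarity of $T^{k-1}$ in the basin of infinity \cite{bj}, and it applies equally to all nearby endomorphisms of $\pk$.

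Trapping is needed to keep the random perturbations of $f$ away from $J_{q+1}$. Without it, one can still integrate \eqref{eq:ddcj} against a cut-off function. This bounds the average curvature of $X_{n,H}$ by $O(nd^{qn})$ on compact sets disjoint from $J_{q+1}$. In view of Proposition \ref{prop:woven}, the examples of \cite{nonlam} show that the bound $O(d^{qn})$ cannot hold in that generality.

Our argument gives square-summable contraction of the disks, but no exponential rate. It also leaves open how large the exceptional region can be for a typical map.

\begin{question}
Is $\wJ_{q+1}\setminus J_{q+1}$ of zero $\sigma_{T^q}$ measure for a generic endomorphism of $\pk$?
\end{question}

By Theorem \ref{thm:main}, a positive answer would show that for generic maps $T^q$ is laminar on all of $J_q\setminus J_{q+1}$.

\end{document}
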